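# The sharp invariance principle for multilinear polynomials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $Q$ be a multilinear polynomial of degree $d$ with variance $1$ and all influences at most $\tau$. We prove that replacing its independent inputs by Gaussians changes its distribution function by $O(\tau^{1/(2d)})$, provided the inputs have enough moments. This rate is optimal for every $d$. We also show that the two polynomials can be coupled to within $\sqrt\tau$, up to logarithmic factors when the inputs are bounded or subexponential. The coupling theorem holds for vector-valued polynomials and needs no nondegeneracy assumption. As applications we obtain a fourth moment theorem for Rademacher chaos that is linear in the moments, and a Peccati–Tudor theorem in Wasserstein distance.

## 1. Introduction

### 1.1 Setting

Let $X=(X_1,\dots,X_n)$ consist of independent blocks $X_i\in\mathbb R^b$ with mean zero and identity covariance. Let $G$ be standard Gaussian in $\mathbb R^{nb}$. A polynomial $Q=\sum_\sigma \hat Q_\sigma x^\sigma:\mathbb R^{nb}\to\mathbb R^m$ is *multilinear* if it is affine in each block. Put
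$$\|Q\|^2=\sum_\sigma|\hat Q_\sigma|^2,\qquad \operatorname{Var}Q=\sum_{\sigma\ne\emptyset}|\hat Q_\sigma|^2,\qquad \operatorname{Inf}_iQ=\sum_{\sigma\text{ meets block }i}|\hat Q_\sigma|^2 .$$
If $\deg Q\le d$, then $\sum_i\operatorname{Inf}_iQ\le d\operatorname{Var}Q$.

### 1.2 Previous results

The theorems of Döbler and Krokowski [DK] and Zheng [Z] show that Rademacher chaos obeys the central limit theorems of Wiener chaos when the maximal influence $\tau$ is small. Behind them is a more basic question: *how far apart are the laws of $Q(X)$ and $Q(G)$, in terms of $\tau$, whether or not they are nearly normal?*

For $d=1$ the answer is the Berry–Esseen theorem. Götze and Tikhomirov [GT] obtained optimal Kolmogorov bounds for quadratic forms. In general degree, the best bounds I know come from the invariance principle of Mossel, O'Donnell and Oleszkiewicz [MOO]; see also [NPR] and [O, §11.6].

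| Distance | Known, third moments | Known, random signs | This paper |
|---|---|---|---|
| Kolmogorov | $\tau^{1/(6d+2)}$ | $\tau^{1/(4d+1)}$ | $\tau^{1/(2d)}$ |
| Kolmogorov, if $Q(G)$ has bounded density | $\tau^{1/8}$ | $\tau^{1/5}$ | $\tau^{1/2}\log^C(1/\tau)$ |
| Wasserstein $W_1$ | $\tau^{1/6}$ | $\tau^{1/4}$ | $\tau^{1/2}\log^C(1/\tau)$ |

Kane [K] improved the principle under a different notion of regularity. Huang, Austern and Orbanz [HAO] extended the first entry of the table to high-dimensional inputs. They also showed that its Lyapunov-sum form is nearly optimal over $n$-dependent heavy-tailed laws, a regime excluded by our moment assumptions.

### 1.3 New results

**Theorem 1 (coupling).** *Let $q\ge24$ and $\|X_i\|_q\le\beta$ for all $i$. Let $Q:\mathbb R^{nb}\to\mathbb R^m$ be multilinear of degree at most $d$, with $\operatorname{Var}Q\le1$ and all influences at most $\tau$. Let $\tau,\varepsilon\in(0,\frac12]$ and $\Lambda=q\beta m\log\frac1{\tau\varepsilon}$. There is a coupling such that*
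$$\mathbb P\Big(|Q(X)-Q(G)|>\sqrt\tau\,(\tau\varepsilon)^{-C/q}\Lambda^C\Big)\le\varepsilon,\qquad C=C(d,b).$$
*If the influence bound is assumed only for $i$ outside a set $H$, the same holds with $G$ replaced by a vector $Y$ with independent blocks, distributed as $X_i$ for $i\in H$ and as $G_i$ for $i\notin H$.*

**Theorem 2 (Berry–Esseen theorem for polynomials).** *For each $d$ there is $q=q(d)$ with the following property. Let $b=m=1$ and $\|X_i\|_q\le\beta$. If $Q$ is multilinear of degree at most $d$, with variance $1$ and all influences at most $\tau$, then*
$$\sup_y\big|\mathbb P(Q(X)\le y)-\mathbb P(Q(G)\le y)\big|\le C(d,\beta)\,\tau^{1/(2d)}.$$
*For every $d$ this is optimal up to the constant, already for random signs.*

Say that $X$ has *light tails* if $\|X_i\|_q\le(\kappa q)^\kappa$ for some $\kappa$, all $i$ and all $q\ge2$. Bounded and subexponential inputs have light tails.

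**Corollary 3.** *In Theorem 1, suppose that $X$ has light tails. Then the coupling radius can be taken to be $\sqrt\tau\,(m\log\frac1{\tau\varepsilon})^C$, with $C=C(d,b,\kappa)$. For all $p\ge1$,*
$$W_p\big(Q(X),Q(G)\big)\le\sqrt\tau\,\big(2mp\log\tfrac1\tau\big)^C .$$
*If $m=1$, then for every $y$,*
$$\big|\mathbb P(Q(X)\le y)-\mathbb P(Q(G)\le y)\big|\le \mathbb P\Big(|Q(G)-y|\le\sqrt\tau\,(2\log\tfrac1\tau)^C\Big)+\tau .$$

The scale $\sqrt\tau$ is optimal even for linear forms. By Corollary 3, every Wasserstein estimate on Wiener chaos, for any target law, transfers to Rademacher chaos at this cost. Here are two applications to normal approximation.

**Corollary 4.** *Let $b=1$ and let $X$ have light tails. Let $Q$ have homogeneous components of degrees between $1$ and $d$, and influences at most $\tau\le\frac12$. Put $F=Q(X)$, and let $N$ be centred Gaussian with the same covariance $\Sigma$.*

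*(a) If $m=1$ and $\Sigma=1$, then*
$$\sup_y|\mathbb P(F\le y)-\mathbb P(N\le y)|\le C\Big(|\mathbb EF^3|+|\mathbb EF^4-3|+\sqrt\tau\,(2\log\tfrac1\tau)^C\Big).$$

*(b) If $\Sigma$ is invertible and $\mathbb EX_i^3=0$ for all $i$, then*
$$W_1(F,N)\le C\Big(\big|\mathbb E|F|^4-\mathbb E|N|^4\big|^{1/2}+\sqrt\tau\,(2\log\tfrac1\tau)^C\Big).$$
*The constants depend only on $d,\kappa,\Sigma$.*

The earlier bounds of type (a) have order $|\mathbb EF^4-3|^{1/2}+\sqrt\tau$ [DK, Z, D]. Part (b) is a Wasserstein version of Zheng's theorem for such inputs.

We do not optimise $q(d)$ or the constants. We do not know whether the logarithms in the Wasserstein bound are needed.

### 1.4 The method

For a test function that varies at scale $\lambda$, Lindeberg's method gives an error $\sqrt\tau/\lambda^3$. We reduce this to about $\sqrt\tau/\lambda$ by two Gaussian integrations by parts.

The usual way to do so is to invert the Malliavin matrix, which may be degenerate. Proposition 8 avoids the inversion. For every polynomial map $Q$ it provides a smooth matrix field $M$ with $\nabla Q\,M=\nabla Q$ outside a set of Gaussian measure $e^{-\theta}$. The Hilbert–Schmidt norms of $M$ and its derivatives are polynomial in $\theta$ and independent of the dimension.

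For light tails, Theorem 1 and the Carbery–Wright inequality already give Theorem 2 up to logarithms. To remove the loss, we show that polynomials that nearly saturate the Carbery–Wright inequality are close to $d$-th powers of affine forms, and we treat these directly.

## 2. Preliminaries

For tensors, $|\cdot|$ is the Hilbert–Schmidt norm. All Hilbert spaces are finite-dimensional.

We use Gaussian hypercontractivity and two small-ball estimates. The first is the Carbery–Wright inequality [CW]: for a nonzero real polynomial $f$ of degree at most $D$,
$$\mathbb P\big(|f(G)|\le z\|f(G)\|_2\big)\le CDz^{1/D}.\tag{1}$$
The second follows by factorisation. If $f$ is univariate of degree $D$ with leading coefficient $\alpha$, then
$$\operatorname{Leb}\{|f|\le z\}\le2D(z/|\alpha|)^{1/D}.\tag{2}$$

**Lemma 5.** *Let $p\ge2$ and $\beta\ge1$. Let $Y$ have independent centred blocks with $\|Y_i\|_p\le\beta$. If $P$ is Hilbert-valued and multilinear of degree at most $d$, then $\|P(Y)\|_p\le(\sqrt p\,\beta)^d\|P\|$.*

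*Proof.* If $\mathbb E[V\mid U]=0$, then $\|U+V\|_p^2\le\|U\|_p^2+(p-1)\|V\|_p^2$ [R]. This extends to Hilbert spaces because they embed isometrically in $L^p$. Writing $P=P_0+\sum_aY_{n,a}P_a$, we get
$$\|P\|_p^2\le\|P_0\|_p^2+p\beta^2\sum_a\|P_a\|_p^2.$$
Induct on $n$. ∎

The next lemma is a form of Kane's strong anticoncentration; see [K, KM].

**Lemma 6.** *If $P$ is a Hilbert-valued polynomial of degree at most $D$, then $\mathbb P(|\nabla P(G)|>u|P(G)|)\le CD^2/u$ for all $u>0$.*

*Proof.* Let $G',\xi$ be further independent standard Gaussian vectors, and put $a(t)=\langle P(G\cos t+G'\sin t),\xi\rangle$. This is a trigonometric polynomial of degree at most $D$. Unless it vanishes identically,
$$|a'/a|\le D+\sum_l|e^{it}-z_l|^{-1}$$
for at most $2D$ complex numbers $z_l$. Hence $\{t\in[0,2\pi]:|a'|>u|a|\}$ has measure at most $CD^2/u$. By rotation invariance, $\mathbb P(|a'(0)|>u|a(0)|)\le CD^2/u$.

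Given $G$, the variables $a(0)$ and $a'(0)$ are centred Gaussian polynomials of degree at most two, with variances $|P(G)|^2$ and $|\nabla P(G)|^2$. By the Paley–Zygmund and Chebyshev inequalities, both $|a'(0)|\ge|\nabla P(G)|/2$ and $|a(0)|\le C|P(G)|$ hold with conditional probability bounded below. The claim follows. ∎

For a vector field $v$, let $\delta(v)=x\cdot v-\operatorname{div}v$, so that $\mathbb E\,\partial_vf(G)=\mathbb E[f\delta(v)](G)$. For a matrix field, $\delta$ acts on each column. We need a weak form of Meyer's inequality with explicit dependence on $p$.

**Lemma 7.** *If a smooth matrix field $v$ and its first two derivatives are bounded, then $\|\delta(v)\|_p\le Cp^{3/2}\sum_{j\le2}\|\nabla^jv\|_p$ for $p\ge2$, in Gaussian $L^p$.*

*Proof.* Let $P_s$ be the Ornstein–Uhlenbeck semigroup, let $s\le1$, and put $\varsigma=\sqrt{1-e^{-2s}}$. Gaussian integration by parts gives
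$$\delta(P_sv)(x)=\varsigma^{-1}\,\mathbb E\big[v(e^{-s}x+\varsigma G')^{\mathsf T}(\varsigma x-e^{-s}G')\big].$$
For Gaussian $x$, the two vectors in parentheses are independent. Thus
$$\|\delta(P_sv)\|_p\le C\sqrt{p/s}\,\|v\|_p.$$

Integrating along the arc $G\cos t+G'\sin t$, as in Pisier's inequality, gives $\|f-P_sf\|_p\le C\sqrt{ps}\,\|\nabla f\|_p$. Since $\nabla P_s=e^{-s}P_s\nabla$, it follows that
$$\|(I-P_s)^2v\|_p\le Cps\big(\|\nabla v\|_p+\|\nabla^2v\|_p\big).$$
Put $A_s=2P_s-P_{2s}$. Then $A_s-A_{2s}=P_s(2I+P_s)(I-P_s)^2$, so
$$\|\delta((A_s-A_{2s})v)\|_p\le Cp^{3/2}\sqrt s\,\big(\|\nabla v\|_p+\|\nabla^2v\|_p\big).$$
Also $\|\delta(A_1v)\|_p\le C\sqrt p\,\|v\|_p$, and $\delta(A_sv)\to\delta(v)$ pointwise as $s\to0$. Sum over $s=2^{-j}$. ∎

## 3. A substitute for nondegeneracy

**Proposition 8.** *Let $J:\mathbb R^N\to\mathbb R^{m\times N}$ have polynomial entries of degree at most $d$, and let $\theta\ge2$ be an integer. There are smooth maps $\rho:\mathbb R^N\to[0,1]$ and $M:\mathbb R^N\to\mathbb R^{N\times N}$ such that*
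$$JM=\rho J,\qquad \mathbb P(\rho(G)\ne1)\le e^{-\theta},\qquad \sup_x\sum_{l\le3}\big(|\nabla^lM|+|\nabla^l\rho|\big)\le(m\theta)^{C(d)}.$$

*Proof.* Assume $J\not\equiv0$. Let $k=\theta^2$, and let $Z=(Z_1,\dots,Z_k)$ be a standard Gaussian $N\times k$ matrix.

**Step 1: a projector attached to $Z$.** Define
$$S(Z)=\mathbb E_w\big[J(Zw)^{\mathsf T}J(Zw)\big],\qquad w\sim\mathcal N(0,I_k).$$
This matrix is a polynomial of degree at most $2d$ in $Z$, and $S(ZO)=S(Z)$ for every orthogonal $k\times k$ matrix $O$. Its range is the span of the rows of all the matrices $J(Zw)$, $w\in\mathbb R^k$. Expanding in monomials of $w$ shows that its rank is at most $m(k+1)^d$.

Let $r\ge1$ be the maximal rank of $S(Z)$, and let $\Pi(Z)$ be the orthogonal projector onto its range. Write $\mathsf e_j(S)$ for the elementary symmetric functions of the eigenvalues, and put
$$P(Z)=\sum_{j=1}^r(-1)^{j-1}\mathsf e_{r-j}(S)S^j=\mathsf e_r(S)\,\Pi(Z).$$
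The second equality is checked on each eigenspace. Thus $P$ is a nonzero invariant polynomial of degree at most $D=2dr$. Wherever $P\ne0$, we have $\Pi=\sqrt r\,P/|P|$.

**Step 2: an invariant cutoff.** Apply Lemma 6 to $P,\nabla P,\dots,\nabla^{D-1}P$. With $R=CD^3$, the inequalities $|\nabla^jP|\le(R/2)^j|P|$ hold for all $j$ with probability at least $0.99$.

Fix a smooth $\psi$ with values in $[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$\chi(Z)=\psi\Big(\sum_{j=1}^DR^{-2j}\frac{|\nabla^jP|^2}{|P|^2}\Big),$$
and $\chi=0$ where $P=0$. The argument of $\psi$ tends to infinity at each zero of $P$, so $\chi$ is smooth. It is invariant under $Z\mapsto ZO$, and $\mathbb P(\chi\ne1)\le0.01$.

Let $\mathbf P=(R^{-j}\nabla^jP)_{0\le j\le D}$. Then $|\nabla^l\mathbf P|\le R^l|\mathbf P|$ everywhere, and $|\mathbf P|^2\le3|P|^2$ on the support of $\chi$. Both $\chi$ and $\chi P/|P|$ are smooth $0$-homogeneous functions of $\mathbf P$. Their $s$-th derivatives with respect to $\mathbf P$ have operator norm at most $C_s|\mathbf P|^{-s}$, independently of the dimension. The chain rule gives
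$$|\nabla^l\chi|+|\nabla^l(\chi\Pi)|\le C\sqrt r\,R^l\qquad(l\le3).\tag{3}$$

Now average over all columns but the first:
$$g(x)=\mathbb E\,\chi(x,Z_2,\dots,Z_k),\qquad M_0(x)=\mathbb E\,(\chi\Pi)(x,Z_2,\dots,Z_k).$$
These functions inherit the bounds (3). The rows of $J(x)$ lie in the range of $\Pi(x,Z_2,\dots,Z_k)$, so $JM_0=gJ$.

**Step 3: from probability $0.99$ to $1-e^{-\theta}$.** Let $B=\{g<\frac12\}$ and $\mu=\mathbb P(G\in B)$. We claim that $\mu\le e^{-\theta}$. Assume $\mu>0$, and put $l=\log(1/\mu)$.

By invariance, $\mathbb E[\chi(Z)\mid Zw]=g(Zw)$ for every unit vector $w$. Take $w$ uniform on $\{\pm k^{-1/2}\}^k$, and put $f(Z)=\mathbb P_w(Zw\in B)$. Then
$$\mu/2\le\mathbb E[f(1-\chi)]\le0.1\,\|f\|_2,$$
so $\mathbb Ef^2\ge25\mu^2$.

Let $w'$ be an independent copy of $w$. Given $w,w'$, the vectors $Zw$ and $Zw'$ are standard Gaussian with correlation $\varrho=w\cdot w'$. By hypercontractivity, both lie in $B$ with probability at most $\mu^{2/(1+|\varrho|)}$. Therefore
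$$\mathbb Ef^2\le\mu^2\,\mathbb Ee^{2l|\varrho|}\le2\mu^2e^{2l^2/k}.$$
It follows that $e^{2l^2/k}\ge12.5$, so $l\ge\sqrt k=\theta$.

Finally, take a smooth $\psi_1$ with values in $[0,1]$, equal to $0$ on $[0,\frac14]$ and to $1$ on $[\frac12,1]$. Then $\rho=\psi_1(g)$ and $M=\psi_1(g)M_0/g$ have the required properties. ∎

## 4. Proof of Theorem 1

We prove the version with the set $H$. In this section, $i$ ranges over blocks outside $H$, and "$j\in i$" means that coordinate $j$ belongs to block $i$. An integer $\theta\ge2$ will be chosen at the end. The letter $K$ denotes quantities of the form $(\Lambda\theta)^{C(d,b)}$.

Take $G$ independent of $X$. Let $Y_t$ have blocks $\sqrt{1-t}\,X_i+\sqrt t\,G_i$ outside $H$, and the blocks of $X$ on $H$.

**Step 1: the scale.** For a given $t$, put
$$U_i=(1+|X_i|)^4\sum_{j\in i}\sum_{l\le2}|\nabla^l\partial_jQ(Y_t)|,\qquad U=\max_iU_i,\qquad p=q/4\ge6.$$
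The two factors in $U_i$ are independent, so Lemma 5 gives $\|U_i\|_p\le K\sqrt{\operatorname{Inf}_iQ}$. Hence
$$\mathbb EU^p\le K^p\tau^{p/2-1},\qquad \Big\|\sum_iU_i^3\Big\|_2\le K\sqrt\tau.\tag{4}$$
Also $\|Q(Y_\tau)-Q(X)\|_2^2\le2d\tau$. Applying Lemma 5 to the blocks $(X_i,G_i)$ gives $\|Q(Y_\tau)-Q(X)\|_p\le K\sqrt\tau$.

We may therefore fix $\lambda=K\sqrt\tau\,(e^\theta/\tau)^{1/p}$ so that, for all $t$,
$$\mathbb E(U/\lambda)^p\le e^{-\theta},\qquad \mathbb P\big(|Q(Y_\tau)-Q(X)|>\lambda\big)\le e^{-\theta}.\tag{5}$$

**Step 2: test functions.** Let $\mathcal C\subset\mathbb R^m$ be closed and nonempty. Put $D(z)=\mathbb E\operatorname{dist}(z+\lambda\xi/\sqrt m,\mathcal C)$, where $\xi$ is standard Gaussian. Then $D$ is $1$-Lipschitz, $|D-\operatorname{dist}(\cdot,\mathcal C)|\le\lambda$, and $\|\nabla^kD\|_{\rm op}\le C(\sqrt m/\lambda)^{k-1}$ for $1\le k\le3$.

Let $h(x)=1/(1+e^{-x})$, and define
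$$\varphi_s(z)=h(s-D(z)/\lambda),\qquad F(t,s)=\mathbb E\varphi_s(Q(Y_t)).$$
We have $|h''|+|h'''|\le Ch'$ and $h'(x+y)\le e^{|y|}h'(x)$. Consequently
$$\|\nabla^k\varphi_s(z+\eta)\|_{\rm op}\le Cm\lambda^{-k}\min\big(1,e^{|\eta|/\lambda}\partial_s\varphi_s(z)\big)\qquad(1\le k\le3).\tag{6}$$
Our goal is the transport inequality
$$|\partial_tF|\le\frac Kt\,\partial_sF+\frac K\tau e^{-\theta/2}\qquad(\tau\le t<1).\tag{7}$$

**Step 3: the derivative in $t$.** Let $f=\varphi_s\circ Q$. Gaussian integration by parts gives
$$2\partial_tF=\sum_i\mathbb E\big[\Delta_if(Y_t)-(1-t)^{-1/2}X_i\cdot\nabla_if(Y_t)\big].$$
Let $Y^{i,u}$ be $Y_t$ with $X_i$ replaced by $uX_i$, and expand both terms about $u=0$. The terms involving at most two derivatives of $f$ cancel, because $X_i$ is centred with identity covariance. What remains is
$$2\partial_tF=\sqrt{1-t}\int_0^1\sum_i\mathbb E\Big[X_i\cdot\nabla_i\Delta_if(Y^{i,u})-(1-u)\nabla_i^3f(Y^{i,u})[X_i,X_i,X_i]\Big]du.$$

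Write $\tilde Q=Q(Y_t)$ and $c_j=\partial_jQ(Y_t)$. Since $Q$ is affine in block $i$, we have $Q(Y^{i,u})=\tilde Q+\eta_i$, where
$$\eta_i=-(1-u)\sqrt{1-t}\sum_{j\in i}X_{i,j}\,c_j.$$
Thus $|\partial_tF|\le C\sup_u\mathbb E_X\mathcal R$, where
$$\mathcal R=\sum_i(1+|X_i|)^3\sum_{j_1,j_2,j_3\in i}\Big|\mathbb E_G\nabla^3\varphi_s(\tilde Q+\eta_i)[c_{j_1},c_{j_2},c_{j_3}]\Big|.$$

**Step 4: two integrations by parts.** Fix $t,u,X$, and regard everything as a function of $G$. Apply Proposition 8 to the matrix $J$ with columns $c_j$. Let $v_j$ be $t^{-1/2}$ times the $j$-th column of $M$. The Jacobian of $\tilde Q$ is $\sqrt t\,J$, so
$$\tilde c_j:=\rho c_j=\partial_{v_j}\tilde Q.$$
Replacing the three vectors $c_j$ by $\tilde c_j$ changes $\mathcal R$ by at most $K\lambda^{-3}\mathbb E_G[1_{\rho\ne1}\sum_iU_i^3]$.

Let $B$ be a smooth tensor field of order $k-1$, with $B$ and $\nabla B$ of polynomial growth. With derivatives of $\varphi_s$ evaluated at $\tilde Q+\eta_i$, integration by parts gives
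$$\mathbb E_G\langle\nabla^k\varphi_s,\tilde c_j\otimes B\rangle=\mathbb E_G\langle\nabla^{k-1}\varphi_s,\delta(v_j)B-\partial_{v_j}B\rangle-\mathbb E_G\langle\nabla^k\varphi_s,\partial_{v_j}\eta_i\otimes B\rangle.\tag{8}$$
Apply (8) with $k=3$, $j=j_1$ and $B=\tilde c_{j_2}\otimes\tilde c_{j_3}$. This produces the four tensors
$$\delta(v_{j_1})\,\tilde c_{j_2}\otimes\tilde c_{j_3},\qquad \partial_{v_{j_1}}\tilde c_{j_2}\otimes\tilde c_{j_3},\qquad \tilde c_{j_2}\otimes\partial_{v_{j_1}}\tilde c_{j_3},\qquad \partial_{v_{j_1}}\eta_i\otimes\tilde c_{j_2}\otimes\tilde c_{j_3}.$$
Each still has an undifferentiated factor $\tilde c_j$. Apply (8) again to that factor.

We obtain a bounded number of terms. For some $k\in\{1,2,3\}$, each integrand is bounded by the product of:

- $\|\nabla^k\varphi_s(\tilde Q+\eta_i)\|_{\rm op}$;
- $k$ factors among $|\nabla^l\tilde c_j|$ and $|\nabla^l\eta_i|$, with $l\le2$ and $j\in i$;
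- exactly two factors among $|v_j|$, $|\nabla v_j|$, $|\delta(v_j)|$ and $|\nabla\delta(v_j)|$, with $j\in i$.

Each factor of the second kind is at most $KU_i(1+|X_i|)^{-3}$. The squares of the factors of the third kind, summed over all $i$ and $j$, equal $W/t$, where
$$W=|M|^2+|\nabla M|^2+|\delta(M)|^2+|\nabla\delta(M)|^2.$$
Since $\nabla\delta(M)=M+\delta(\nabla M)$, Lemma 7 and Proposition 8 give $\|W\|_{L^\theta(G)}\le K$.

Put $\bar U=U/\lambda$ and $\Psi=\partial_s\varphi_s(\tilde Q)$. Using (6) and $|\eta_i|\le U$, we obtain
$$\mathcal R\le\frac Kt\,\mathbb E_G\Big[W(\bar U+\bar U^3)\min(1,e^{\bar U}\Psi)\Big]+\frac K{\lambda^3}\,\mathbb E_G\Big[1_{\rho\ne1}\sum_iU_i^3\Big].$$
The event $W>e\|W\|_\theta$ has probability at most $e^{-\theta}$. Split off this event and the event $\bar U>1$, and use Cauchy–Schwarz:
$$\mathcal R\le\frac Kt\Big(\mathbb E_G\Psi+e^{-\theta/2}+(\mathbb E_G\bar U^p)^{1/2}\Big)+\frac{Ke^{-\theta/2}}{\lambda^3}\Big\|\sum_iU_i^3\Big\|_{L^2(G)}.$$
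This bound no longer involves $M$ or $\rho$. Averaging over $X$, and using (4), (5) and $\lambda\ge\sqrt\tau$, proves (7).

**Step 5: conclusion.** Let $s(t)=\theta+2+K\log(t/\tau)$, with $K$ as in (7). Then
$$\frac d{dt}F(t,s(t))\ge-K\tau^{-1}e^{-\theta/2}.$$
Within distance $\lambda$ of $\mathcal C$ we have $\varphi_{s(\tau)}\ge1-e^{-\theta}$. Beyond distance $r=\lambda(s(1)+\theta+1)$ we have $\varphi_{s(1)}\le e^{-\theta}$. Together with (5), this gives
$$\mathbb P(Q(X)\in\mathcal C)\le\mathbb P\big(\operatorname{dist}(Q(Y_1),\mathcal C)\le r\big)+3e^{-\theta}+K\tau^{-1}e^{-\theta/2}.$$
Choose $\theta=\lceil A\log(\Lambda/(\tau\varepsilon))\rceil$ with $A=A(d,b)$ large. Then the additive error is at most $\varepsilon$, and $r\le\sqrt\tau(\tau\varepsilon)^{-C/q}\Lambda^C$. Since $\mathcal C$ was arbitrary, Strassen's theorem gives the coupling. ∎

We record one consequence. Let $b=m=1$, and let $P$ be multilinear of degree at most $d$, with variance $\sigma^2$ and influences at most $I$. Apply Theorem 1 to $P/\sqrt{\sigma^2+2I}$ with $\varepsilon=\tau=I/(\sigma^2+2I)$, and use Cauchy–Schwarz on the exceptional event. This gives
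$$W_1\big(P(X),P(G)\big)\le C(d,q,\beta)\sqrt I\,(2+\sigma^2/I)^{A/q},\qquad A=A(d).\tag{9}$$

## 5. The upper bound in Theorem 2

The case $d=1$ is the Berry–Esseen theorem, so let $d\ge2$. Replacing $Q$ by $Q-y$, we take $y=0$. Put
$$T=\sqrt\tau,\qquad \ell=T^{1/d}.$$
We must bound the error by $C\ell$, and we may assume that $T$ is small. Enlarge $\beta$ so that $G$ also satisfies the moment assumption.

**Conventions.** Constants $C$ depend on $d,q,\beta$. The letter $L$ denotes quantities $CT^{-A/q}$, where $A$ depends only on $d$ and may change from line to line. Finitely many values of $A$ occur. We fix $q=q(d)$ so large that every such $L$ is at most $\ell^{-1/10}$ for small $T$.

An event is *negligible* if its probability is at most $CT$. We write $V=\tilde O(z)$ if $|V|\le zL$ outside a negligible event. By Markov's inequality, $\|V\|_{q/d}\le zL$ implies $V=\tilde O(z)$. We use this with Lemma 5 without further comment. For a general polynomial, $\|\cdot\|$ is the Gaussian $L^2$ norm.

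By Theorem 1, the error is at most $\mathbb P(|Q(G)|\le TL)+T$. We may therefore assume, for a large constant $C_0$, that
$$\mathbb P(|Q(G)|\le TL)\ge C_0\ell.\tag{10}$$

### Step 1: $Q$ is close to a power of an affine form

Apply Lemma 6 with $u=1/\ell$ to $Q,\dots,\nabla^{d-2}Q$. By (10), the event
$$\mathcal E_0=\big\{|\nabla^kQ(G)|\le\ell^{d-k}L\ \text{ for }0\le k\le d-1\big\}$$
has probability at least $\ell$. In particular, it is not contained in a negligible event.

Let $n_k=\|\nabla^kQ\|$. By the Poincaré inequality, $n_1\ge1$ and $\nabla^kQ(G)-\mathbb E\nabla^kQ(G)=\tilde O(n_{k+1})$. Evaluating on $\mathcal E_0$ gives $n_k\le L(\ell+n_{k+1})$ for $1\le k<d$. Hence the constant tensor $\nabla^dQ$ has norm at least $1/L$.

Write $\nabla^{d-1}Q(x)=\mathcal Ax+\text{const}$. Let $\lambda_1\ge\lambda_2\ge\cdots$ be the singular values of $\mathcal A$, and put $w^2=\sum_{j\ge2}\lambda_j^2$. By Anderson's inequality,
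$$\mathbb P\Big(\sum_j\lambda_j^2G_j^2\le\ell^2L\Big)\ge\ell.$$
Looking at the first two coordinates gives $\lambda_2^2\le\lambda_1\lambda_2\le\ell L$. Also $\sum_{j\ge2}\lambda_j^2G_j^2=w^2+\tilde O(\lambda_2w)$. Thus $w^2\le\ell^2L+\lambda_2wL$, and so $w\le\ell^{1/2}L$.

By symmetry, $\nabla^dQ$ is within $dw$ of a multiple of $a_0^{\otimes d}$, where $a_0$ is the top right singular vector of $\mathcal A$. So the degree-$d$ part $Q_d$ of $Q$ satisfies $|Q_d(a_0)|\ge1/L$.

Let $a$ maximise $|Q_d|$ on the unit sphere, and put $\alpha=Q_d(a)$. Then $\nabla Q_d(a)=d\alpha a$, while $|\partial_iQ_d(a)|\le T$ by Cauchy–Schwarz. Therefore
$$1/L\le|\alpha|\le1,\qquad \nu:=\max_i|a_i|\le T/|\alpha|.\tag{11}$$

Put $S=a\cdot x$ and $x^\perp=x-Sa$, and expand $Q$ in powers of $S$. The coefficient of $S^{d-1}$ is constant, because $\nabla Q_d(a)\cdot x^\perp=0$. So for some $s_0\in\mathbb R$,
$$Q=\alpha u^d+\sum_{k=0}^{d-2}u^kR_k(x^\perp),\qquad u=S-s_0,\qquad R_k=\frac{\partial_a^kQ(x-ua)}{k!}.$$

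On $\mathcal E_0$ we have $|u|\le\ell L$, since $\partial_a^{d-1}Q=d!\,\alpha u$. Taylor's formula then gives $|R_k|\le\ell^{d-k}L$ on $\mathcal E_0$. The variables $u$ and $x^\perp$ are independent under the Gaussian measure, and $\mathbb P(|u|\le\ell L)\le\ell L$. Hence $\mathbb P(|R_k|\le\ell^{d-k}L)\ge1/L$, and (1) yields
$$\|R_k\|\le\ell^{d-k}L.\tag{12}$$

Put $B=1+|s_0|$. Since $\mathbb P(|u|\le1)\ge\ell$, we have $B\le L$. By (12), $\operatorname{Var}(\alpha u^d)\ge\frac14$, so $1/|\alpha|\le CB^d$.

Restricting a polynomial of degree at most $d$ to the hyperplane $S=s_0$ multiplies its norm by at most $CB^d$. This follows by expanding in Hermite polynomials of $S$. Differentiating the formula for $R_k$ therefore gives
$$\|\partial_iR_k\|\le CB^d(T+\nu)\le T_*:=CB^{2d}T.\tag{13}$$

The density of $\mathcal N(-s_0,1)$ is at most $Ce^{-s_0^2/4}$ on $[-1,1]$. This factor will absorb the powers of $B$. Put $\omega=e^{-s_0^2/4}|\alpha|^{-1/d}$. Then
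$$\omega T_*^{1/d}\le C\ell.\tag{14}$$

### Step 2: a multilinear form of the decomposition

Let $\pi$ be the orthogonal projection onto multilinear polynomials in Gaussian $L^2$, and put $P_k=\pi R_k$. By (12) and (13),
$$\|P_k\|\le\ell^{d-k}L,\qquad \operatorname{Inf}_iP_k\le T_*^2.$$

Let $R$ have degree at most $d$. Multiplication by $x_i$ and differentiation in $x_i$ produce a multilinear term from a non-multilinear Hermite monomial only if that monomial is $(x_i^2-1)x^\sigma$ with $i\notin\sigma$. Hence
$$\|\pi(u(R-\pi R))\|+\|\pi\partial_a(R-\pi R)\|\le C\nu\|R\|.\tag{15}$$
For multilinear $P$ we also have
$$uP-\pi(uP)=\sum_ia_i(x_i^2-1)\partial_iP.$$
The right side is multilinear in the centred blocks $(x_i,x_i^2-1)$, with coefficient norm at most $C\nu\|P\|$. Thus, evaluated at $X$, we have $\pi(uR)=u\,\pi R+\tilde O(\nu\|R\|)$. Since $u=\tilde O(1)$, iteration gives
$$\pi(u^kR_k)=u^kP_k+\tilde O(T\ell^2).$$
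Since $\partial_aR_k=0$, (15) also gives
$$\|\partial_aP_k\|\le T\ell^2L.\tag{16}$$

For the leading term, put $p_j=\sum_ia_i^jx_i^j$. As formal power series,
$$\sum_{j\ge0}\frac{z^j}{j!}\pi(u^j)=e^{z^2/2-zs_0}\prod_i(1+za_ix_i)=\exp\Big(zu-\frac{z^2}2(p_2-1)+\frac{z^3}3p_3-\cdots\Big).\tag{17}$$
Evaluated at $X$, the power sums of order at most $d$ satisfy
$$p_2-1=\tilde O(T),\qquad p_3=\mathbb Ep_3+\tilde O(T^2),\qquad |\mathbb Ep_3|\le C\nu,\qquad p_j=\tilde O(T^2)\quad(j\ge4).$$
Since $Q=\pi Q$, we conclude that
$$Q(X)=\alpha u^d+\sum_{k=0}^{d-2}u^kP_k(X)+E+u\,\tilde O(T)+\tilde O(T\ell^2).\tag{18}$$
Here $E=\alpha(1-p_2)$ if $d=2$. If $d\ge3$, then $E$ is a constant with $|E|\le CT$, by (11).

We will control $E$ through an affine form $\mathcal L$. If $d\ge3$, let $\mathcal L=E$. If $d=2$, take independent random signs $\xi_i$, put $\mu_i=\mathbb EX_i^3$, and let
$$X_i'=(X_i^2-1-\mu_iX_i+\xi_i)/\varsigma_i,$$
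where $\varsigma_i\in[1,C]$ normalises the variance. The blocks $(X_i,X_i')$ have identity covariance and bounded $L^{q/2}$ norm. We use them as the inputs from now on, and set
$$\mathcal L=\alpha\sum_ia_i^2(\mu_iX_i+\varsigma_iX_i')=-E+\alpha\sum_ia_i^2\xi_i.$$
In both cases,
$$\|\mathcal L\|\le CT,\qquad \operatorname{Inf}_i\mathcal L\le T^4L,\qquad \mathbb P\big(|\mathcal L|\ge|E|\ \big|\ X_1,\dots,X_n\big)\ge\tfrac12.\tag{19}$$

### Step 3: replacing all but a few inputs

By Theorem 1 with $\varepsilon=T$, there is a coupling radius $TL_1$ valid for all $\mathbb R^{d+1}$-valued multilinear polynomials of degree at most $d$, variance at most $2$ and influences at most $(d+1)T_*^2$. Here $L_1$ is a fixed quantity of type $L$. Let
$$H=\{i:\operatorname{Inf}_iP_0>(T/L_1)^2\}.$$
Since $\|P_0\|\le TL$, we have $|H|\le L$. The set $H$ does not depend on the law of $X$.

Apply the second part of Theorem 1 to
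$$(S,\ P_1,\dots,P_{d-2},\ L_1P_0,\ L_1\mathcal L).$$
We obtain a coupling of $X$ with a vector $Y$ that is Gaussian outside $H$. Off a negligible event, $S,P_1,\dots,P_{d-2}$ change by at most $TL$, while $P_0$ and $\mathcal L$ change by at most $T$.

Let $a'$ be the normalised restriction of $a$ to $H^c$. Then $|a-a'|\le TL$. Write the Gaussian inputs of the $P_k$ as $S'a'+\Gamma$, where $S'$ is standard Gaussian and $\Gamma\perp a'$ is independent of $S'$. Define
$$v=S'-s_0,\qquad r_k=P_k(0,\Gamma)\ \ (k\ge1),\qquad r_0(x_H)=P_0(x_H,\Gamma),\qquad g(v)=\alpha v^d+\sum_{k=1}^{d-2}r_kv^k.$$

By (16), $\|\partial_{a'}P_k\|\le T\ell^2L$. Taylor's formula along $a'$ gives $P_k(Y)=P_k(Y_H,\Gamma)+\tilde O(T\ell^2)$. The part of $P_k$ that involves $x_H$ has norm at most $T_*\sqrt{|H|}\le TL$. Hence $P_k(X)=r_k+\tilde O(T)$ for $k\ge1$. Also $u=v+\tilde O(T)$.

Substituting in (18), we find that off a negligible event
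$$|Q(X)-g(v)-r_0(Y_H)|\le|E|+2T+|v|TL.\tag{20}$$

We have $r_k=\tilde O(\ell^{d-k})$ for all $k\ge0$, and $E=\tilde O(T)$. So if $|v|\ge\ell^{1/2}$, both $Q(X)$ and $g(v)+r_0(Y_H)$ have the sign of $\alpha v^d$, off a negligible event. Up to a negligible event, their signs can therefore differ only on
$$\mathcal E=\{|u|\le2\ell^{1/2},\ |Q(X)|\le|E|+3T\}.$$
This event depends only on $X_1,\dots,X_n$. By (19) and (20),
$$\mathbb P(\mathcal E)\le2\,\mathbb P\big(|v|\le1,\ |g(v)+r_0(Y_H)|\le2|\mathcal L(Y)|+CT\big)+CT.$$

Write $\mathcal L(Y)=cS'+\mathcal L'$, where $|c|+\|\mathcal L'\|_2\le CT$ and $S'$ is independent of $(\mathcal L',\Gamma,Y_H)$. Condition on the latter and apply (2) in the variable $v$. By (14),
$$\mathbb P(\mathcal E)\le C\omega\,\mathbb E(BT+|\mathcal L'|)^{1/d}+CT\le C\ell.$$
We have proved that
$$\big|\mathbb P(Q(X)\le0)-\mathbb P(g(v)+r_0(X_H)\le0)\big|\le C\ell,\tag{21}$$
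where $X_H$, $v$ and $\Gamma$ are independent in the second probability. The same argument applies with $G$ in place of $X$.

### Step 4: replacing the remaining inputs

Given $\Gamma$, the function $r_0$ is a multilinear polynomial in $x_H$. Let $\sigma^2$ be its variance and $I_i$ its influences. These are nonnegative polynomials in $\Gamma$ of degree at most $2d$. They satisfy $\sum_iI_i\le d\sigma^2$, and the restriction estimate of Step 1 gives $\mathbb EI_i\le CT_*^2$. Put
$$I=T_*^2+\max_iI_i,\qquad K=2+\mathbb E\sigma^2/T_*^2.$$
By hypercontractivity,
$$\mathbb EI^{q/2}\le CT_*^q+C\sum_i(\mathbb EI_i)^{q/2}\le CT_*^qK.$$

Given $\Gamma$, couple $r_0(X_H)$ and $r_0(G_H)$ by their quantiles, independently of $v$. Call their difference $\Delta$. By (9), Cauchy–Schwarz and Jensen's inequality,
$$\mathbb E|\Delta|\le CT_*K^{(A+1)/q}\le CT_*K^{1/32},$$
provided $q$ is large enough.

Off a negligible event, $g(v)+r_0(X_H)$ and $g(v)+r_0(G_H)$ have the same sign when $|v|>1$. It remains to bound
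$$\mathbb P\big(|v|\le1,\ |g(v)+r_0(G_H)|\le|\Delta|\big).$$
We split according to whether $|\Delta|$ exceeds $z=T_*K^{1/16}$.

**The case $|\Delta|>z$.** By (2) and $d\ge2$, the contribution is at most
$$C\omega\,\mathbb E\big[|\Delta|^{1/d}1_{|\Delta|>z}\big]\le C\omega z^{1/d-1}\mathbb E|\Delta|\le C\omega T_*^{1/d}.$$

**The case $|\Delta|\le z$.** Let $\vartheta=\min(1,(z/\sigma)^{1/d})$. By (1), $\mathbb P(\sigma^2\le T_*^2K^{1/2})\le CK^{-1/(4d)}$. Hence
$$\mathbb E\vartheta\le C\bar\vartheta,\qquad \bar\vartheta:=K^{-1/(8d)}.$$
Fix $\gamma>0$ and condition on $\Gamma$.

- The set of $v$ with $|g'(v)|\le\gamma$ has length at most $C(\gamma/|\alpha|)^{1/(d-1)}$, by (2). For each such $v$, (1) gives $\mathbb P_{G_H}(|g(v)+r_0(G_H)|\le z)\le C\vartheta$.
- For each value of $G_H$, the set of $v$ with $|g'(v)|>\gamma$ and $|g(v)+r_0(G_H)|\le z$ has length at most $2dz/\gamma$.

The contribution of this case is therefore at most
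$$Ce^{-s_0^2/4}\Big((\gamma/|\alpha|)^{1/(d-1)}\bar\vartheta+z/\gamma\Big).$$
Choose $\gamma=|\alpha|^{1/d}(z/\bar\vartheta)^{1-1/d}$. The bound becomes
$$C\omega z^{1/d}\bar\vartheta^{\,1-1/d}\le C\omega T_*^{1/d}.$$

By (14), both cases contribute at most $C\ell$. Together with (21) for $X$ and for $G$, this proves the upper bound. ∎

## 6. Sharpness and the corollaries

**Sharpness.** Let $X$ consist of random signs, and put $S_n=n^{-1/2}\sum_{i=1}^nx_i$. For $Q=S_n$ we have $\tau=1/n$, and $Q(X)$ lies in a lattice of spacing $2\sqrt\tau$. So the scale $\sqrt\tau$ in Theorem 1 and Corollary 3 cannot be improved. The same example shows that Theorem 2 is sharp for $d=1$.

For $d\ge2$ we perturb a power by a small linear term, a known type of example (compare [K, HAO]). Let
$$Q_n=Tx_0+\pi(S_n^d).$$
For large $n$, its influences are at most $T^2$ and its variance is at least $1$. Normalising the variance thus keeps the influences below $T^2$.

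By (17) and the central limit theorem, $Q_n(X)$ and $Q_n(G)$ converge in law to $TX_0+N^d$ and $TG_0+N^d$, where $N$ is an independent standard Gaussian. Both limit laws are continuous. By dominated convergence, as $T\to0$,
$$T^{-1/d}\Big(\mathbb P(TX_0+N^d\le Tz)-\mathbb P(TG_0+N^d\le Tz)\Big)\longrightarrow\frac{\mathbb E\Phi(z-X_0)-\mathbb E\Phi(z-G_0)}{\sqrt{2\pi}}.$$
Here $\Phi(r)=\operatorname{sgn}(r)|r|^{1/d}$ for odd $d$, and $\Phi(r)=2r_+^{1/d}$ for even $d$.

The second expectation is smooth in $z$, while the first is not differentiable at $z=1$. So the limit is nonzero for some $z$. For every small $\tau=T^2$, this gives a polynomial with Kolmogorov error at least $c_d\tau^{1/(2d)}$, and completes the proof of Theorem 2. ∎

**Proof of Corollary 3.** Take $q=\max(24,\log\frac1{\tau\varepsilon})$ in Theorem 1. For the $W_p$ bound, take $\varepsilon=\tau^p$. By Cauchy–Schwarz and Lemma 5, the exceptional event contributes at most
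$$\varepsilon^{1/(2p)}\|Q(X)-Q(G)\|_{2p}\le\sqrt\tau\,(2p)^C.$$
For the last assertion, take $\varepsilon=\tau$. ∎

**Proof of Corollary 4.** (a) Nourdin and Peccati [NP, Theorem 1.2 and its proof] show that
$$d_{TV}(Q(G),N)\le C_d\max\big(|\mathbb EQ(G)^3|,\ |\mathbb EQ(G)^4-3|\big).$$
Replace the inputs by Gaussians one at a time. By Lemma 5, step $i$ changes the third and fourth moments of $Q$ by at most $C(\operatorname{Inf}_iQ)^{3/2}$. The total change is at most $C\sqrt\tau$. Now apply Corollary 3, using
$$\mathbb P(|Q(G)-y|\le r)\le r+d_{TV}(Q(G),N).$$

(b) Nourdin and Rosiński [NR, Theorem 4.3] show that
$$W_1(Q(G),N)\le C_\Sigma\big(\mathbb E|Q(G)|^4-\mathbb E|N|^4\big)^{1/2}.$$
The first three moments of $X_i$ and $G_i$ agree, so step $i$ changes $\mathbb E|Q|^4$ by at most $C(\operatorname{Inf}_iQ)^2$. The total change is at most $C\tau$. Apply Corollary 3 to a rescaling of $Q$, and use the triangle inequality. ∎
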